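# Almost jet ampleness of complete intersections in nearly optimal degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng proved that a general complete intersection of $c$ hypersurfaces in a projective $n$-fold is almost $k$-jet ample at the minimal order $k=\lceil n/c\rceil-1$, once the degree exceeds a bound that is super-exponential in $n$. We show that degree $(2k+1)(3k+1)n^2$ suffices. When $c$ divides $n$, we show that this is optimal up to a factor $O(\log^2(k+1))$. For hypersurfaces, the optimal degree is therefore $n^{4+o(1)}$. For a twisted form of the property, the upper and lower bounds agree up to a constant.

## 1. Introduction

Jet differentials with a negative twist vanish along entire curves, so a complex projective manifold $Z$ with enough of them is Kobayashi hyperbolic. To make this precise, let $\pi_k:Z_k\to Z$ be the Demailly–Semple tower [Dem97]. Let $Z_k^{\rm reg}$ be the open set of $k$-jets of immersed curves modulo reparametrization, and $Z_k^{\rm sing}$ its complement.

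Following [Den20], $Z$ is *almost $k$-jet ample* if some $\mathcal O_{Z_k}(a_k,\dots,a_1)$ with $a_i\ge0$ has its augmented base locus in $Z_k^{\rm sing}$. One obtains $\mathcal O_{Z_k}(a_1+\dots+a_k)$ from this bundle by adding an effective divisor supported in $Z_k^{\rm sing}$ [Dem97, §6]. The condition is thus equivalent to $\mathbf B_+(\mathcal O_{Z_k}(1))\subset Z_k^{\rm sing}$. For $k=1$ it says that $\Omega_Z$ is ample.

A smooth complete intersection of codimension $c$ in $\mathbb P^n$ has no jet differentials of order $1\le k<n/c-1$ and positive weight [Div08]. Diverio and Trapani [DT10] conjectured that for $k\ge n/c-1$ the invariant jet bundles of a general complete intersection of high degree are ample. The case $k=1$ is Debarre's conjecture, proved by Brotbek–Darondeau [BD18] and Xie [Xie18]. In orders $3$ and $4$, Diverio [Div26] recently gave counterexamples with arbitrarily large weights. The statement that holds in every order is the following, which builds on Brotbek's work [Bro17].

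**Theorem 1.1 (Deng [Den20, Theorem C]).** *Let $A$ be a very ample line bundle on a projective $n$-fold $X$. The intersection of $c$ general members of $|A^d|$ is almost $k$-jet ample if $k\ge n/c-1$ and*
$$d\ge 2c\,n^{c\lceil n/c\rceil+1}\lceil n/c\rceil^{c\lceil n/c\rceil+3}.$$

Polynomial bounds have since been found for related statements. Coskun and Riedl [CR20] obtained one for the ampleness of $\Omega_Z$ when $c\ge2\dim Z-2$. Bérczi and Kirwan [BK24] obtained a quartic bound for the hyperbolicity of generic hypersurfaces in $\mathbb P^n$; see also [Cad24]. These proofs pass to a larger ambient dimension by the technique of Riedl and Yang [RY22], which requires more equations or a higher jet order than Theorem 1.1. Guo, Hou and Xie [GHX26] prove, without jet differentials, that almost every hypersurface of degree $d\ge2n-2$ is hyperbolic for large $n$. None of these results gives the conclusion of Theorem 1.1 at a minimal order $k\ge2$.

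Our aim is to find the degree that this conclusion requires. We allow a twist: for a rational number $0\le\delta\le1$, say that $Z\subset X$ is *$\delta$-almost $k$-jet ample* if
$$\mathbf B_+\big(\mathcal O_{Z_k}(1)\otimes\pi_k^*A^{-\delta}\big)\subset Z_k^{\rm sing}.$$
This is almost $k$-jet ampleness for $\delta=0$, and it becomes stronger as $\delta$ grows.

**Theorem A.** *Let $A$ be a very ample line bundle on a projective manifold $X$ of dimension $n$. Let $1\le c\le n-1$ and $k=\lceil n/c\rceil-1$. The intersection $Z$ of general hypersurfaces $H_i\in|A^{d_i}|$, $1\le i\le c$, is almost $k$-jet ample if*
$$d_i\ge(2k+1)(3k+1)\,n^2\quad\text{for all } i.$$
*More precisely, put $\varepsilon=c(k+1)-n$ and $\theta=(k+1)\frac{c+\varepsilon}{1+\varepsilon}$. Then $\theta\le n$, and $Z$ is $\delta$-almost $k$-jet ample if all $d_i\ge(2k+1)(3k+1+\delta k/2)\,n\theta$.*

As in [Den20], almost jet ampleness in all higher orders follows from [Dem97, Lemma 7.6]. The first bound equals $12n^2$ for $k=1$ and is less than $6n^4$ for hypersurfaces. Our second result shows that it cannot be lowered much.

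**Theorem B.** *Let $n=c(k+1)$ with $c,k\ge1$. Put $J=3+\lfloor\log_2\min(k,1/\delta)\rfloor$, where $1/0=\infty$. If*
$$d\le\frac{n^2k^2}{5000\,J^2},$$
*then the intersection of $c$ very general hypersurfaces of degree $d$ in $\mathbb P^n$ is not $\delta$-almost $k$-jet ample for $A=\mathcal O(1)$.*

Let $d_\delta(n,c)$ be the least positive degree from which on general complete intersections of codimension $c$, in every pair $(X,A)$ of dimension $n$, are $\delta$-almost $(\lceil n/c\rceil-1)$-jet ample. The two theorems give the following.

**Corollary C.** *If $n=c(k+1)$, then*
$$\frac{n^2k^2}{5000\,J^2}<d_\delta(n,c)\le7n^2(k+1)^2 .$$
*In particular $d_0(n,1)=n^{4+o(1)}$. For each fixed $\delta>0$, the number $d_\delta(n,c)$ has exact order $n^4/c^2$, uniformly over the proper divisors $c$ of $n$.*

We do not determine the logarithmic factor for $\delta=0$, and we prove no lower bound when $c\nmid n$.

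Both theorems rest on one observation. If a general zero locus contains a negative curve, then after adding variables to the equations, negative curves become dense in a zero locus of the same kind. This is a variant of the idea of [RY22], which was applied to negative curves in [CR20]. Here the new variables enter linearly and the base $X$ does not change, so no jet order is lost. For Theorem A, density contradicts Siu's bigness criterion, used in the manner of [Div09, Bro14]. For Theorem B, density gives a vanishing theorem, which we apply to leading terms of jet differentials. Such leading terms also underlie [Div08, Div26].

Section 2 proves the density statement on punctual Quot schemes. Section 3 derives an effective nefness theorem and Theorem A. Section 4 proves Theorem B.

## 2. Punctual Quot schemes and negative curves

### 2.1. Setting

Let $X$ be a projective manifold of dimension $n$ with a very ample line bundle $A$, and put $R=\bigoplus R_j=\operatorname{Sym}H^0(X,A)$. Fix positive integers $\ell,m,c$.

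For a vector bundle $\mathcal V$ on $X$, let $Q(\mathcal V)$ be the reduced projective scheme of pairs $y=(x,\mathcal V\twoheadrightarrow\mathcal Q_y)$, where $\mathcal Q_y$ has length $\ell$ and is supported at the point $x=\pi(y)$. Let $E_j$ be the tautological bundle of rank $\ell$ with fibres $H^0(\mathcal Q_y\otimes A^j)$. Put
$$w=c_1(E_0),\qquad h=c_1(\pi^*A).$$

Suppose a projective manifold $W$ maps to $Q(\mathcal V)$. The universal quotient on $W\times X$ is killed by a power of the ideal of the graph of $\pi$. Filtering by the powers of this ideal gives
$$[E_j]=[E_0\otimes\pi^*A^j]\quad\text{in }K(W).\tag{2.1}$$
In particular $c_1(E_j)\equiv w+j\ell h$. By Grothendieck's embedding of the Quot scheme, $w+jh$ is ample for $j\gg0$.

Fix a rational number $\tau\ge0$. A *negative curve* is a complete integral curve $C$ with $(w-\tau h)\cdot C<0$.

Let $Y\subset Q(\mathcal O_X^m)$ be closed and irreducible. For $y\in Y$, let $I_j(y)$ be the kernel of the evaluation map $R_j^m\to E_{j,y}$. Given $\rho\ge1$, we call $Y$ *$\rho$-regular* if this map is onto and $I_{j+1}(y)=R_1I_j(y)$ for all $y\in Y$ and $j\ge\rho$.

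Assume that $Y$ is $\rho$-regular and that $b:=\dim Y-c\ell\ge1$. Fix integers $e,d_1,\dots,d_c,s$ with
$$\rho\le e\le\min d_i,\qquad s\ge\Big\lfloor\frac b{e-\rho+1}\Big\rfloor+c.\tag{2.2}$$
Each $F\in\Sigma:=\prod_iR_{d_i}^m$ defines a section of $\bigoplus_iE_{d_i}$. Its zero locus in $Y$ is denoted $Y_F$, and similar notation is used for other zero loci.

We now add variables. Put
$$\mathcal V_s=\mathcal O_X^m\oplus(A^{-e})^{\oplus s},\qquad \Theta=\Big(\prod_iR_{d_i-e}\Big)^s,\qquad\Sigma_s=\Sigma\times\Theta .$$
For $V\subset Y$, let $V^{(s)}$ be the total space of $E_e^{\oplus s}|_V$. A point $(y,z_1,\dots,z_s)$ is an extension of $\mathcal O_X^m\to\mathcal Q_y$ to $\mathcal V_s$. Thus $V^{(s)}$ is locally closed in $Q(\mathcal V_s)$, and on it $E_j,w,h$ are pulled back from $V$.

An element $F'=(F,G_1,\dots,G_s)\in\Sigma_s$ gives sections of the bundles $\mathcal V_s\otimes A^{d_i}$, hence a section of $\bigoplus E_{d_i}$ on $Q(\mathcal V_s)$. Its zero locus in $V^{(s)}$ is
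$$V^{(s)}_{F'}=\Big\{(y,z):F(y)+\sum_jG_jz_j=0\Big\}.$$

### 2.2. Spreading negative curves

**Lemma 2.1.** *Let $y\in Y$, and let $L\subset M_y:=\bigoplus_iI_{d_i}(y)$ be a subspace of codimension at most $b$. There is $G\in\Theta$ such that $L+\sum_jG_jI_e(y)=M_y$.*

*Proof.* Write $I_j=I_j(y)$. Consider first a linear surjection $\phi:I_d\to N\ne0$ with $d\ge e$. For $\rho\le j\le e$, let $r_j$ be the dimension of
$$U_j(\psi)=\phi(\psi_1\cdots\psi_{d-j}I_j)$$
for general $\psi_1,\dots,\psi_{d-j}\in R_1$. These subspaces span $N$, because $R_{d-j}I_j=I_d$. Hence $r_\rho\ge1$. Also $r_j\le r_{j+1}$, because $\psi_1I_j\subset I_{j+1}$.

If $r_j=r_{j+1}$, the rational map $\psi\mapsto U_j(\psi)$ does not depend on $\psi_1$. It is symmetric, so it is constant, and then $r_j=\dim N$. It follows that
$$r_e\ge\min(\dim N,\,e-\rho+1).$$
Passing to the quotient and repeating, we span $N$ by at most $\lceil\dim N/(e-\rho+1)\rceil$ subspaces $\phi(gI_e)$ with $g\in R_{d-e}$.

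Now filter $M_y/L$ by the images of the first $i$ summands of $M_y$. The $i$-th graded piece is a quotient of $I_{d_i}$, of dimension $q_i$, say. Apply the above to it, using elements $G_j$ whose only nonzero component is the $i$-th. The total number of elements used is at most $\sum_i\lceil q_i/(e-\rho+1)\rceil\le s$. ∎

**Proposition 2.2.** *Suppose that the set of $F\in\Sigma$ for which $Y_F$ contains a negative curve is not contained in a countable union of proper subvarieties. Then there is an irreducible closed $V\subset Y$ such that, for general $F'\in\Sigma_s$, the set $V^{(s)}_{F'}$ is nonempty and the negative curves contained in it have Zariski dense union.*

*If $(X,A)=(\mathbb P^n,\mathcal O(1))$ and $Y$ is an orbit of $\mathrm{GL}_{n+1}\times\mathrm{GL}_m$, one can take $V=Y$.*

*Proof.* The pairs $(C,F)$ with $C\subset Y_F$ a negative curve form countably many irreducible families. One of these dominates $\Sigma$. In the homogeneous case, enlarge it by taking all its translates under the group.

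The pairs $(y,F)$ with $y\in C$, for $(C,F)$ in this family, form an irreducible constructible set. Let $V$ be the closure of its image in $Y$. All curves of the family lie in $V$, and $V=Y$ in the homogeneous case. By generic smoothness, the constructible set contains a dense smooth locally closed subset $B$ that maps submersively to the smooth locus of $V$.

Fix $(y_0,F_0)\in B$. We have $\dim B\ge\dim\Sigma$ and $\dim M_{y_0}=\dim\Sigma-c\ell$. Hence the fibre $B_{y_0}$ has codimension at most $\dim V-c\ell\le b$ in $M_{y_0}$. By Lemma 2.1 there is $G^0\in\Theta$ with
$$T_{F_0}B_{y_0}+\sum_jG^0_jI_e(y_0)=M_{y_0}.\tag{2.3}$$

Let $\mathcal Y\subset V^{(s)}\times\Sigma_s$ be the universal zero locus. It is a vector bundle over $V^{(s)}$, so it is irreducible. Its points with $z=0$ show that it dominates $\Sigma_s$. Define
$$\Phi:B\times\Theta\times(R_e^m)^s\to\mathcal Y,\qquad\big((y,F),G,g\big)\mapsto\Big(y,\ g(y),\ F-\sum_jG_jg_j,\ G\Big).$$
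The composite of $\Phi$ with the projection to $V^{(s)}\times\Theta$ is a submersion. The fibre of $\mathcal Y$ over $(y_0,0,G^0)$ is $M_{y_0}$. By (2.3), its tangent space lies in the image of $d\Phi$ at $((y_0,F_0),G^0,0)$. So $\Phi$ is a submersion at this point, and is therefore dominant.

Take any $((y,F),G,g)$ in the source, and a negative curve $C\subset V_F$ through $y$. Then $\{(y',g(y')):y'\in C\}$ is a negative curve through $(y,g(y))$. It lies in $V^{(s)}_{F'}$ for $F'=(F-\sum G_jg_j,G)$. Finally, the image of $\Phi$ contains a dense open subset of $\mathcal Y$, and such a subset is dense in a general fibre of $\mathcal Y\to\Sigma_s$. ∎

## 3. An effective nefness theorem

### 3.1. Nefness on general zero loci

We use two standard results. Siu's criterion says that if $\alpha,\beta$ are nef rational classes on a projective variety of dimension $r$ and $\alpha^r>r\alpha^{r-1}\beta$, then $\alpha-\beta$ is big [Laz04, Theorem 2.2.15]. The Fulton–Lazarsfeld theorem implies that a Schur class of a globally generated bundle has nonnegative degree against any product of nef divisor classes [Laz04, §8.3].

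**Theorem 3.1.** *In the setting of §2.1, suppose that $\varepsilon:=c\ell-n\ge0$. Put $e_1=e+\ell-1$, and assume that*
$$D:=\min d_i-e_1>(b+s\ell)(e_1\ell+\tau)\frac{c+\varepsilon}{1+\varepsilon}.\tag{3.1}$$
*Then $w-\tau h$ is nef on $Y_F$ for very general $F\in\Sigma$.*

*Proof.* Suppose not, and take $V$ from Proposition 2.2. Let $W$ be a projective resolution of the closure of $V^{(s)}$ in $Q(\mathcal V_s)$. Let $W^\circ\subset W$ be a dense open set mapping isomorphically onto an open subset of $V^{(s)}$.

The bundle $\mathcal V_s\otimes A^e$ is generated by $R_e^m\oplus\mathbb C^s$. Moreover $R_j$ separates $(\ell-1)$-jets for $j\ge\ell-1$, and each $\mathcal Q_y$ is killed by $\mathfrak m_{\pi(y)}^\ell$. So on all of $Q(\mathcal V_s)$ the bundle $\mathcal E:=E_{e_1}$ is globally generated, and $\bigoplus E_{d_i}$ is generated by $\Sigma_s$.

By Bertini's theorem, for general $F'$ the zero locus $T=W_{F'}$ is smooth of pure dimension
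$$r=\dim V+s\ell-c\ell\le b+s\ell,$$
and each of its components meets $W^\circ$. By Proposition 2.2, $T$ is nonempty and strict transforms of negative curves are dense in it. Thus $r\ge1$, and $w-\tau h$ is big on no component of $T$. We will contradict this.

Put $v=c_1(\mathcal E)\equiv w+e_1\ell h$ and $D_i=d_i-e_1$. By (2.1), the class $[T]$ is a positive multiple of
$$\sum_{j=0}^{c\ell}\gamma_jh^{c\ell-j},\qquad\text{where}\quad\gamma_j=\sum_{u_1+\dots+u_c=j}\ \prod_iD_i^{-u_i}c_{u_i}(\mathcal E).$$

Write $\alpha\preceq\alpha'$ if $\alpha'-\alpha$ is a nonnegative combination of Schur classes of $\mathcal E$. By Pieri's rule, this order is preserved by multiplication by Chern classes, and $c_u(\mathcal E)\preceq v\,c_{u-1}(\mathcal E)$ for $u\ge1$. In each term of $(j+1)\gamma_{j+1}$, write $j+1=\sum u_i$ and apply the last inequality to the $i$-th factor. This gives
$$(j+1)\gamma_{j+1}\preceq\frac{c+j}D\,v\gamma_j .$$
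Hence $\gamma_{j+1}\preceq\beta v\gamma_j$ for $j\ge\varepsilon$, where $\beta=\frac{c+\varepsilon}{(1+\varepsilon)D}$.

Since $h^{n+1}=0$, the class $(\beta v-h)[T]$ is a positive multiple of
$$\sum_{j=\varepsilon}^{c\ell}(\beta v\gamma_j-\gamma_{j+1})\,h^{c\ell-j}.$$
It therefore has nonnegative degree against products of nef classes.

For small rational $\eta>0$, the class $v_\eta=v+\eta h$ is ample on $Q(\mathcal V_s)$, since $v$ is nef and $v+jh$ is ample for $j\gg0$. Thus $v_\eta^r\cdot T>0$, and
$$h\,v_\eta^{r-1}\cdot T\le\beta\,v\,v_\eta^{r-1}\cdot T\le\beta\,v_\eta^r\cdot T.$$
By (3.1), we have $r\beta(e_1\ell+\tau+\eta)<1$ for small $\eta$. On some component of $T$, Siu's criterion then shows that
$$v_\eta-(e_1\ell+\tau+\eta)h\equiv w-\tau h$$
is big, a contradiction. ∎

### 3.2. Proof of Theorem A

We first check that $\theta\le n$. Equality holds if $\varepsilon=0$. If $\varepsilon\ge1$, then $\theta\le(k+1)(c+1)/2\le ck+1\le n$. It remains to prove the last assertion of the theorem.

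Take $m=1$ and $\ell=k+1$. Let $Y\subset Q(\mathcal O_X)$ be the closure of the set of subschemes isomorphic to $\operatorname{Spec}\mathbb C[\zeta]/(\zeta^{k+1})$. This is the curvilinear compactification of $X_k^{\rm reg}$ studied in [Ber17]. It is irreducible of dimension $n+k(n-1)$.

A subscheme of length $\ell$ of a projective space has Castelnuovo–Mumford regularity at most $\ell$, so $Y$ is $\ell$-regular. We have $b=(n-c-1)\ell+1$. The choices $\rho=\ell$, $e=2k+1$ and $s=n-1$ satisfy (2.2), and they give
$$e_1=3k+1,\qquad b+s\ell\le(2k+1)(n-1).$$

Put $k'=k\ell/2$. The hypothesis on the degrees implies
$$\min d_i-(3k+1)>(2k+1)(n-1)(3k+1+\delta k/2)\,\theta .$$
So (3.1) holds for some rational $\tau>\delta k'$. By Theorem 3.1, $w-\tau h$ is nef on some $Y_F$. As $w+jh$ is ample for $j\gg0$, the class $w-\delta k'h$ is ample on this $Y_F$. Ampleness is open in proper families. Hence the same holds for general $F\in\prod H^0(X,A^{d_i})$. Let $Z$ be the smooth complete intersection defined by such an $F$.

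Sending a regular jet to its image subscheme defines an injective morphism $\iota:Z_k^{\rm reg}\to Y_F$. Choose a projective manifold $\tilde Z$ and a birational morphism $\nu:\tilde Z\to Z_k$, an isomorphism over $Z_k^{\rm reg}$, such that $\iota$ extends to $\tilde\iota:\tilde Z\to Y_F$.

The sections $\sigma_0\wedge\dots\wedge\sigma_k$ with $\sigma_i\in H^0(X,A^k)$ generate $\det E_k$. In the basis $1,\zeta,\dots,\zeta^k$, their values at a regular jet are, up to a common nonzero factor, the Wronskians $W(\sigma_0,\dots,\sigma_k)$. These Wronskians are global sections of $\mathcal O_{Z_k}(k')\otimes\pi_k^*A^{k\ell}$ [Bro17, §2]. On $\tilde Z$ their linear system thus has moving part $\tilde\iota^*\det E_k$, and its fixed part $\Delta$ lies over $Z_k^{\rm sing}$. With $L=\mathcal O_{Z_k}(1)\otimes\pi_k^*A^{-\delta}$, we obtain
$$k'\nu^*L\equiv\tilde\iota^*(w-\delta k'h)+\Delta .$$

The first class on the right is nef. Since $\iota$ is injective, it has positive top self-intersection on every subvariety meeting $Z_k^{\rm reg}$. By Nakamaye's theorem [Laz04, Theorem 10.3.5], the augmented base locus of a nef and big class is the union of the subvarieties on which its top self-intersection vanishes. Hence $\mathbf B_+(\nu^*L)$ misses $Z_k^{\rm reg}$. Finally $\nu^{-1}\mathbf B_+(L)\subset\mathbf B_+(\nu^*L)$ by [BBP13, Proposition 2.3]. So $\mathbf B_+(L)\subset Z_k^{\rm sing}$. ∎

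## 4. On the optimal degree

We write $\Gamma^\lambda$ for the Schur functor of a partition $\lambda$, with $\Gamma^{(j)}=\operatorname{Sym}^j$.

### 4.1. A vanishing theorem for general cokernel bundles

**Lemma 4.1.** *Let $w,h$ be nef classes on a projective scheme of pure dimension $b\ge1$. Suppose that $w^b>0$ and $w^{b-1}h=\sigma w^b$ with $\sigma>0$. If $b\ge2$, suppose also that $w^{b-2}h^2\le\frac12\sigma^2w^b$. Then $w-\frac2{b\sigma}h$ is not nef.*

*Proof.* Put $\tau=2/(b\sigma)$ and $f(t)=(w-th)^b$. If $w-\tau h$ is nef, then $f'''\le0$ on $[0,\tau]$. Taylor's formula gives
$$0\le f(\tau)\le\Big(1-2+\frac{b-1}b\Big)w^b<0,$$
which is impossible. ∎

**Proposition 4.2.** *Let $c,p\ge1$, $m\ge2cp$, $M\ge2m+c-1$ and $d_0\ge p$. Put $\tau=\frac{2d_0}{cp(m-p)}$. On $\Pi=\mathbb P^{cp}$, let $K_g$ be the cokernel of a very general map $g:\mathcal O(-d_0)^c\to\mathcal O^M$. Then $K_g$ is locally free, and*
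$$H^0\big(\Pi,(\Gamma^\lambda K_g)(-t)\big)=0$$
*whenever $\lambda$ has at most $p$ parts and $t>(\tau+p^2)\lambda_1$.*

*Proof.* A general $c\times m$ matrix of forms has rank $c$ everywhere on $\Pi$, since $m-c+1>cp$. So all the cokernels below are locally free.

*Step 1: one negative curve.* Use §2.1 with $X=\Pi$, $\ell=p$ and all $d_i=d_0$. Let $Y=\Pi\times\mathrm{Gr}$, where $\mathrm{Gr}$ is the Grassmannian of $p$-dimensional quotients of $\mathbb C^m$. It parametrizes the quotients $\mathcal O^m\to\mathbb C_x^p$. It is homogeneous and $1$-regular, and $b=p(m-p)$. The bundle $E_0$ is the universal quotient bundle $\mathcal Q$.

For general $F$ we have $[Y_F]=c_{cp}(\mathcal Q(d_0)^{\oplus c})$. Hence
$$w^{b-j}h^j\cdot Y_F=d_0^{cp-j}\int_{\rm Gr}c_j(\mathcal Q^{\oplus c})\,w^{b-j}.$$
Here $c_1(\mathcal Q^{\oplus c})=cw$ and $c_2(\mathcal Q^{\oplus c})=\binom c2w^2+c\,c_2(\mathcal Q)$. For $b\ge2$, Pieri's rule and the hook length formula give
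$$\frac{\int c_2(\mathcal Q)w^{b-2}}{\int w^b}=\frac{(p-1)(m-p+1)}{2(b-1)}\le\frac12,$$
where the inequality uses $m\ge2p$. So Lemma 4.1 applies with $\sigma=c/d_0$. It shows that $Y_F$ contains a curve on which $w-\tau h$ is negative.

*Step 2: spreading.* Apply Proposition 2.2 with $e=p$ and $s=M-m\ge m-p+c$. For general $F'=(F,G)$, negative curves are dense in $Y^{(s)}_{F'}$. Put
$$K'=\operatorname{coker}\big(F':\mathcal O(-d_0)^c\to\mathcal O^m\oplus\mathcal O(-p)^s\big).$$
Then $Y^{(s)}_{F'}$ is a dense open subset of the Grassmann bundle of rank $p$ quotients of $K'$.

Suppose that $(\Gamma^\lambda K')(-t)$ has a nonzero section. Since $\lambda$ has at most $p$ parts, it induces a nonzero section of $(\Gamma^\lambda\mathcal Q)(-t)$ on the Grassmann bundle, hence on some negative curve $C\subset Y^{(s)}_{F'}$.

On $C$, the bundle $\mathcal Q$ is a quotient of $\mathcal O^m$. With $\bar\lambda=(\lambda_1-\lambda_p,\dots,\lambda_1-\lambda_1)$, it follows that
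$$\Gamma^\lambda\mathcal Q\simeq(\Gamma^{\bar\lambda}\mathcal Q)^*\otimes(\det\mathcal Q)^{\lambda_1}$$
embeds in a sum of copies of $(\det\mathcal Q)^{\lambda_1}$. Therefore $t\,h\cdot C\le\lambda_1w\cdot C$. Since $0\le w\cdot C<\tau h\cdot C$, we get $t\le\tau\lambda_1$.

*Step 3: specialization.* Let $z_0$ be a nonzero linear form and take $g=(F,z_0^pG)$. The map
$$(z_0^p,1):\mathcal O^m\oplus\mathcal O^s\to\mathcal O(p)^m\oplus\mathcal O^s$$
induces a generic isomorphism $K_g\to K'(p)$. Thus $\Gamma^\lambda K_g\subset(\Gamma^\lambda K')(p|\lambda|)$. As $|\lambda|\le p\lambda_1$, Step 2 gives the required vanishing for this $g$. Semicontinuity gives it for very general $g$. ∎

### 4.2. Vanishing on polar loci

From now on $n=c(k+1)$ and $d>k$. Let $Z\subset\mathbb P^n$ be defined by very general forms $F=(F_1,\dots,F_c)$ of degree $d$. Let $K$ be the bundle on $Z$ with
$$K^*=\ker\big(dF:\mathcal O^{n+1}\to\mathcal O(d-1)^c\big).$$
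Put $o=(1,0,\dots,0)$. For $a\le k$, define the polar locus
$$S_a=\{[x]:F(x+\zeta o)\equiv0\bmod\zeta^{a+1}\}=\{\partial_0^jF_i=0:\ 0\le j\le a,\ 1\le i\le c\}.$$
We have $[o]\notin Z$, and away from $[o]$ the values of these equations can be prescribed freely. So $S_a$ is a smooth complete intersection of dimension $c(k-a)$. It is nonempty, and it is irreducible if $a<k$.

**Proposition 4.3.** *Let $p,a$ be integers with $1\le p\le k/12$ and $k/2\le a\le k-2p$. Put*
$$\kappa=\frac{24d}{c^2kp^2}+p.$$
*If $\mathcal O(-t)\otimes\bigotimes_{j=a+1}^k\operatorname{Sym}^{\alpha_j}K$ has a nonzero section on $S_a$, then*
$$t\le\kappa\,(\alpha_{a+1}+\dots+\alpha_{a+2p}).$$

*Proof.* Put $r=k-a$ and $q=r-p$. By Pieri's rule, some $(\Gamma^\lambda K)(-t)$ has a nonzero section, where $\lambda$ has at most $r$ parts and dominates the decreasing rearrangement of $\alpha$. Dominance gives
$$p\lambda_{q+1}\le\lambda_{r-2p+1}+\dots+\lambda_r\le\alpha_{a+1}+\dots+\alpha_{a+2p}.$$
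It is thus enough to fix $\lambda$ and $t>p\kappa\lambda_{q+1}$, and to prove that $(\Gamma^\lambda K)(-t)$ has no nonzero section on $S_a$ for general $F$.

*Step 1: fixing part of the flag.* By Borel–Weil, these sections are the sections of $\bigotimes_j(U_j/U_{j-1})^{-\lambda_j}\otimes\mathcal O(-t)$ on the integral variety of flags
$$U_1\subset\dots\subset U_r\subset K_x^*,\qquad x\in S_a,\quad\dim U_j=j.$$
Project this variety to the variety of flags $U_1\subset\dots\subset U_q\subset\mathbb C^{n+1}$. A fibre is a flag bundle of $K^*/U_q$ over
$$S'=\{x\in S_a:dF_x|_{U_q}=0\}.$$
The scheme $S'$ is cut out in $\mathbb P^n$ by $n-cp$ equations, so the projection is onto. Put $\lambda'=(\lambda_{q+1},\dots,\lambda_r)$ and $K'=(K^*/U_q)^*$. It suffices to prove that
$$H^0\big(S',(\Gamma^{\lambda'}K')(-t)\big)=0\tag{4.1}$$
for a general pair $(F,U_q)$.

Consider the open set of pairs for which $\dim S'=cp$ and $dF$ has rank $c$ along $S'$. Over it the schemes $S'$ form a flat family and $K'$ is a vector bundle. By semicontinuity, we need (4.1) for only one such pair.

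*Step 2: a special pair.* Name the $n+1$ coordinates
$$x_0,\dots,x_{c(k-p)-1},\qquad y_1,\dots,y_c,\qquad z_0,\dots,z_{cp}.$$
Let $U_q$ be spanned by the directions of $x_1,\dots,x_q$. The set of monomials
$$\mathcal M=\{x_0,x_0^2,\dots,x_0^a,x_1,\dots,x_q\}$$
has $k-p$ elements. For $\omega\in\mathcal M$, let $\partial^\omega$ be the corresponding derivative. Then $S'$ is defined by the $F_i$ and the $\partial^\omega F_i$.

Label the $x$-variables bijectively as $x_{i,\omega}$, with $1\le i\le c$ and $\omega\in\mathcal M$, in such a way that $x_{1,x_0^a}=x_0$ and $x_{1,x_j}=x_j$ for $1\le j\le q$. Set
$$F_i=\sum_{\omega\in\mathcal M}\omega\,x_{i,\omega}^{\,d-\deg\omega}+y_i^d+\sum_{j>q}x_j\,g_{ij}(z),$$
where $g=(g_{ij})$ is a very general matrix of forms of degree $d-1$. The number of columns of $g$ is
$$M=c(k-p)-q-1\ge ca-1.$$

The forms $\partial^\omega F_i$ involve only the $x$-variables. The form $\partial_0^aF_1$ is a nonzero multiple of $x_0^{d-a}$, and $\partial_jF_1=dx_j^{d-1}$ for $1\le j\le q$. Modulo $x_0,\dots,x_q$, each remaining $\partial^\omega F_i$ is a nonzero multiple of a positive power of $x_{i,\omega}$. So $\mathcal A=\mathbb C[x]/(\partial^\omega F_i)$ is Artinian.

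Each $F_i$ is monic in $y_i$ and involves no other $y$-variable. Hence the homogeneous coordinate ring of $S'$ is free over $\mathcal A[z]$, with a basis of monomials in $y$. Filter it first by a graded composition series of $\mathcal A$, and then by these monomials. This shows that $\mathcal O_{S'}$ has a finite filtration with quotients $\mathcal O_\Pi(-j)$, $j\ge0$, where $\Pi=\{x=y=0\}\simeq\mathbb P^{cp}$.

On $\Pi$ we have $dF_i=\sum_{j>q}g_{ij}\,dx_j$. Thus $K'|_\Pi$ is the direct sum of $K_g$ and a trivial bundle. Consequently $\Gamma^{\lambda'}K'|_\Pi$ is a direct sum of bundles $\Gamma^\nu K_g$ with $\nu\subset\lambda'$.

*Step 3: conclusion.* Apply Proposition 4.2 with $d_0=d-1$ and $m=c\lfloor(a-1)/2\rfloor$. Since $k\ge12$ and $a\ge k/2$, we have
$$m\ge ck/6\ge2cp,\qquad M\ge2m+c-1,\qquad m-p\ge ck/12.$$
In particular $dF$ has rank $c$ along $\Pi$, and $\tau+p^2\le p\kappa$. Since $t>p\kappa\lambda'_1$, none of the bundles $(\Gamma^\nu K_g)(-t-j)$ above has a nonzero section. This proves (4.1). ∎

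### 4.3. Leading terms of jet differentials

Let $P$ be a global jet differential on $Z$ of order $k$ and weight $N>0$, with values in $\mathcal O(-\delta N)$, where $\delta N$ is an integer. We do not need $P$ to be invariant. Pull it back to the punctured affine cone $\hat Z$. It becomes a function on $k$-jets $f(\zeta)$ of $\hat Z$ satisfying
$$P(uf(\zeta))=u^{-\delta N}P(f),\qquad P(f(u\zeta))=u^NP(f)\qquad(u\in\mathbb C^*).\tag{4.2}$$

For $k/2\le a\le k$, let $\mathcal J_a$ be the set of $k$-jets of $\hat Z$ of the form
$$f(\zeta)=x+\zeta o+\sum_{j=a+1}^k\xi_j\zeta^j.$$
Necessarily $[x]\in S_a$. These sets grow as $a$ decreases, and $\mathcal J_k$ is a nonempty set of jets of lines.

Where a given $c\times c$ minor of $dF$ is nonzero, the other $n+1-c$ linear coordinates are local coordinates on $\hat Z$. Let $\eta_j$ be the corresponding part of $\xi_j$. Then $\eta_{a+1},\dots,\eta_k$ are free fibre coordinates on $\mathcal J_a$ over the cone on $S_a$. The function $P|_{\mathcal J_a}$ is a polynomial in them of weighted degree at most $N$, where $\eta_j$ has weight $j$.

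Since $2(a+1)>k$, the equations of $\mathcal J_a$ are affine-linear in the $\xi_j$. A change of chart therefore has the form
$$\eta_j\longmapsto\phi(x)\eta_j+(\text{an affine function of the }\eta_i\text{ with }i<j),\tag{4.3}$$
where $\phi$ is the transition matrix of $K^*$. If $P|_{\mathcal J_a}\neq0$, its weighted degree is thus independent of the chart. Write this degree as $N-\mu_a$, so that $\mu_a\ge0$.

**Lemma 4.4.** *Suppose that $P|_{\mathcal J_k}\ne0$, so that $\mu_k=N$. Let $p,a,\kappa$ be as in Proposition 4.3, and assume that $\kappa\le k/2$. Then*
$$\mu_{a+2p}\ge2\mu_a\qquad\text{and}\qquad\mu_{a+2p}\ge(\delta+1/k)N.$$

*Proof.* Put $a'=a+2p$. Order the multidegrees $\alpha=(\deg\eta_j)_{a<j\le k}$ first by $\sum_{j>a'}j\alpha_j$, then by $\sum_{j>a}j\alpha_j$, and then lexicographically. This order is compatible with addition, and in it $\eta_k>\dots>\eta_{a+1}>1$.

By (4.3) and the irreducibility of $S_a$, the leading multidegree $\alpha$ of $P|_{\mathcal J_a}$ is the same in every chart. The leading terms glue to a nonzero section of $\bigotimes_j\operatorname{Sym}^{\alpha_j}K$ over the cone on $S_a$. Put
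$$\mu=N-\sum_jj\alpha_j\ \ge\ \mu_a,\qquad|\alpha|=\sum_j\alpha_j .$$

The map $f(\zeta)\mapsto uf(\zeta/u)$ preserves $\mathcal J_a$. It sends $(x,\eta_j)$ to $(ux,u^{1-j}\eta_j)$, and by (4.2) it multiplies $P$ by $u^{-\delta N-N}$. So the leading term is homogeneous in $x$ of degree $-t$, where
$$t=\delta N+\mu+|\alpha|.$$

One obtains $P|_{\mathcal J_{a'}}$ from $P|_{\mathcal J_a}$ by restricting $[x]$ to $S_{a'}$ and setting $\eta_j=0$ for $a<j\le a'$. By our choice of order, this gives $\sum_{j>a'}j\alpha_j\ge N-\mu_{a'}$. Proposition 4.3 and the inequality $\kappa\le a$ now yield
$$\delta N+\mu+|\alpha|\le\kappa\sum_{a<j\le a'}\alpha_j\le\sum_{a<j\le a'}j\alpha_j\le\mu_{a'}-\mu .$$
The first assertion follows from $\mu\ge\mu_a$. The second follows from $\mu\ge0$ and $\mu+|\alpha|\ge N/k$. ∎

### 4.4. Proof of Theorem B

Suppose that $d\le n^2k^2/(5000J^2)$ and that $Z$ is very general and $\delta$-almost $k$-jet ample. If $d\le k$, then $Z$ is Fano and contains a rational curve, which contradicts hyperbolicity. So $d>k$.

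*Case 1: $k\ge4J$.* Take $p=\lfloor k/(4J)\rfloor$. As $J\ge3$, we have
$$\frac k{8J}\le p\le\frac k{12},\qquad ck\ge\frac{12n}{13}.$$
Therefore
$$\kappa\le\frac{24\cdot64\cdot169}{5000\cdot144}\,k+\frac k{12}<\frac k2 .$$

A jet in $\mathcal J_k$ defines a point of $Z_k^{\rm reg}$. The stable base locus is contained in the augmented base locus, and sections of $\mathcal O_{Z_k}(N)$ are jet differentials of weight $N$ [Dem97, Theorem 6.8]. Hence there is $P$ as in §4.3 with $P|_{\mathcal J_k}\ne0$.

Put $a_i=k-2pi$ for $0\le i\le J$. All these integers are at least $k/2$. Applying Lemma 4.4 to $a_1,\dots,a_J$ gives
$$N=\mu_{a_0}\ge2^{J-1}\mu_{a_{J-1}}\ge2^{J-1}(\delta+1/k)N.$$
The last expression exceeds $N$ by the definition of $J$, a contradiction.

*Case 2: $k<4J$.* Now $d<n^2/300$. If $c=1$, the inequality $k<4(3+\log_2k)$ forces $n\le32$. Then $d<n=k+1$, which was excluded. So $c\ge2$.

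Fix a linear subspace $\Lambda\simeq\mathbb P^{c-1}$. It is disjoint from the general $Z$. Let
$$T=\{([x],[y])\in\mathbb P^n\times\Lambda:F(x+\zeta y)\equiv0\bmod\zeta^{k+1}\}.$$
By Bertini's theorem on $(\mathbb P^n\setminus\Lambda)\times\Lambda$, this is a complete intersection of dimension $b=c-1$. Its equations have bidegrees $(d-j,j)$ for $0\le j\le k$, each repeated $c$ times.

Let $h$ and $w$ be the hyperplane classes of $\mathbb P^n$ and $\Lambda$. On $T$, the ratio $w^{b-i}h^i/w^b$ is the $i$-th elementary symmetric function of the numbers $j/(d-j)$, each repeated $c$ times. So Lemma 4.1 applies with
$$\sigma=c\sum_{j=0}^k\frac j{d-j}\ge\frac{nk}{2d}.$$

The $k$-jet of the line $x+\zeta y$ defines a morphism $T\to Z_k^{\rm reg}$. The tangent line bundle of this family has class $h-w$, so $\mathcal O_{Z_k}(1)$ pulls back to $w-h$. This class is nef, because the image of $T$ avoids $\mathbf B_+(\mathcal O_{Z_k}(1))$. Lemma 4.1 then forces $2/(b\sigma)>1$, and hence
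$$d>\frac{(c-1)nk}4\ge\frac{n^2}{16}.$$
This contradicts $d<n^2/300$. ∎

## References

[BBP13] S. Boucksom, A. Broustet, G. Pacienza, *Uniruledness of stable base loci of adjoint linear systems via Mori theory*, Math. Z. 275 (2013).

[BD18] D. Brotbek, L. Darondeau, *Complete intersection varieties with ample cotangent bundles*, Invent. Math. 212 (2018).

[Ber17] G. Bérczi, *Tautological integrals on curvilinear Hilbert schemes*, Geom. Topol. 21 (2017).

[BK24] G. Bérczi, F. Kirwan, *Non-reductive geometric invariant theory and hyperbolicity*, Invent. Math. 235 (2024).

[Bro14] D. Brotbek, *Hyperbolicity related problems for complete intersection varieties*, Compos. Math. 150 (2014).

[Bro17] D. Brotbek, *On the hyperbolicity of general hypersurfaces*, Publ. Math. IHÉS 126 (2017).

[Cad24] B. Cadorel, *Hyperbolicity of generic hypersurfaces of polynomial degree via Green-Griffiths jet differentials*, arXiv:2406.19003.

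[CR20] I. Coskun, E. Riedl, *Effective bounds on ampleness of cotangent bundles*, arXiv:1810.07666.

[Dem97] J.-P. Demailly, *Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials*, Proc. Sympos. Pure Math. 62 (1997).

[Den20] Y. Deng, *On the Diverio-Trapani conjecture*, Ann. Sci. Éc. Norm. Supér. 53 (2020); arXiv:1703.07560.

[Div08] S. Diverio, *Differential equations on complex projective hypersurfaces of low dimension*, Compos. Math. 144 (2008).

[Div09] S. Diverio, *Existence of global invariant jet differentials on projective hypersurfaces of high degree*, Math. Ann. 344 (2009).

[Div26] S. Diverio, *Obstructions to the ampleness of invariant jet differentials on complete intersections*, arXiv:2609.33710.

[DT10] S. Diverio, S. Trapani, *A remark on the codimension of the Green-Griffiths locus of generic projective hypersurfaces of high degree*, J. Reine Angew. Math. 649 (2010).

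[GHX26] B. Guo, L. Hou, S.-Y. Xie, *Kobayashi hyperbolicity conjecture*, arXiv:2612.13488.

[Laz04] R. Lazarsfeld, *Positivity in algebraic geometry I, II*, Springer, 2004.

[RY22] E. Riedl, D. Yang, *Applications of a Grassmannian technique in hypersurfaces*, arXiv:1806.02364.

[Xie18] S.-Y. Xie, *On the ampleness of the cotangent bundles of complete intersections*, Invent. Math. 212 (2018).
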